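\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Br}{\mathfrak B}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Rigid reflections and band generators]{Rigid reflections of arbitrary Coxeter groups and\\ powers of band generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
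The rigid reflections of a Coxeter group are those read off from non-self-crossing curves. For a one-parameter family of rank $3$ groups, K.-H. Lee and J. Yu showed that they are in bijection with the reduced positive roots of a symmetric rank $2$ Kac--Moody algebra. In this paper, we classify the rigid reflections of every Coxeter group of finite rank. Two curves give the same reflection exactly when they lie in one orbit of the group generated by the powers $\sigma_{ij}^{m_{ij}}$ of the band generators of the braid group, and this group is the full Hurwitz stabilizer of the simple reflections. It follows that every dual Artin group is isomorphic to the corresponding standard Artin group, and that the Lee--Yu bijection extends to non-symmetric Kac--Moody algebras.
\end{abstract}

\maketitle

\section{Introduction}

The indecomposable rigid representations of an acyclic quiver are determined by their dimension vectors, and hence by certain reflections in the Weyl group. These are the reflections that occur in shortest factorizations of a Coxeter element \cite{IS,HK}. K.-H. Lee and K. Lee \cite{LL} proposed to describe them by non-self-crossing curves, and this description was established in \cite{FT,Ngu}. In \cite{LL1} the same curves were used to define the \emph{rigid reflections} of any Coxeter group
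\[ W=\langle s_1,\dots,s_n \ :\ s_i^2=(s_is_j)^{m_{ij}}=e\rangle,\qquad m_{ij}\in\{2,3,\dots\}\cup\{\infty\}. \]
Each curve $\eta$ gives a reflection $s(\eta)$. As soon as some $m_{ij}$ is finite, different curves may give the same reflection, and to classify the rigid reflections is to decide when this happens.

For the rank $3$ groups $W(m)$ with $m_{12}=m_{23}=m$ and $m_{13}=\infty$, an answer was conjectured in \cite{LL1}: the line segments attached to the reduced positive roots of a rank $2$ Kac--Moody algebra give each rigid reflection exactly once. Surjectivity was proved there, and K.-H. Lee and J. Yu \cite{LY} proved injectivity by computing Gr\"obner--Shirshov normal forms.

To state a general answer, regard the curves as lying in a disc with $n$ punctures, on which the braid group $\Br_n$ acts. Let
\[ \sigma_{ij}=\sigma_{j-1}\cdots\sigma_{i+1}\,\sigma_i\,\sigma_{i+1}^{-1}\cdots\sigma_{j-1}^{-1}\qquad(1\le i<j\le n) \]
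be the band generators \cite{BKL}, and put
\[ G=\langle\,\sigma_{ij}^{m_{ij}}\ :\ i<j,\ m_{ij}<\infty\,\rangle\subset\Br_n . \]
The elements of $G$ do not change $s(\eta)$. In this paper, we prove that there are no other coincidences.

\begin{thm}\label{thm-in}
For every Coxeter group $W$ of finite rank, the function $\eta\mapsto s(\eta)$ induces a bijection from the set of $G$-orbits of non-self-crossing curves onto the set of rigid reflections of $W$.
\end{thm}

We deduce this from a statement on the Hurwitz action of $\Br_n$ on $W^n$.

\begin{thm}\label{thm-main}
For every Coxeter group $W$ of finite rank, the stabilizer of $(s_1,\dots,s_n)$ in $\Br_n$ is equal to $G$.
\end{thm}

Theorem \ref{thm-main} was known in type $A$ by Catanese and Wajnryb \cite{CW} and in types $ADE$ by D\"orner \cite{Do}; see \cite{Lo} for an account. Recently, O'Brien \cite{OB} showed that $G$ accounts for the coincidences among curves when all $m_{ij}\ge4$. He also reports related results for $m_{ij}\ge 3$ in an unpublished preprint of Kluitmann, which we have not seen.

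O'Brien's aim was the conjecture that the Artin group of $W$ is isomorphic to its dual Artin group. This conjecture has been proved for finite $W$ \cite{Be,BW}, for affine $W$ \cite{MS}, in rank $3$ \cite{DPS}, for certain combinations of these by Resteghini (see \cite{OB}), and when all $m_{ij}\ge4$ \cite{OB}. As in \cite{OB}, it follows from Theorem \ref{thm-in}, and we obtain it in general.

\begin{cor}\label{cor-dual}
For every Coxeter group of finite rank and every Coxeter element, the canonical map from the Artin group to the dual Artin group is an isomorphism.
\end{cor}

The reduced roots of \cite{LL1,LY} turn out to be a system of representatives for the $G$-orbits. We prove this for the larger family $W(p,q)$ of rank $3$ groups with $m_{12}=p$, $m_{23}=q$ and $m_{13}=\infty$. Let $\mathcal H(p,q)$ be the Kac--Moody algebra with Cartan matrix $\left(\begin{smallmatrix}2&-q\\-p&2\end{smallmatrix}\right)$. A root $[a,b]$ is \emph{reduced} if $\gcd(a,b)=1$ and $ab\ne0$, and $s([a,b])$ is the reflection of the line segment from $(0,0)$ to $(a,b)$; see Section \ref{family}.

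\begin{thm}\label{thm-pq}
For all integers $p,q\ge2$, the function $[a,b]\mapsto s([a,b])$ is a bijection from the set of reduced positive roots of $\mathcal H(p,q)$ onto the set of rigid reflections of $W(p,q)$.
\end{thm}

The case $p=q$ is the main theorem of \cite{LY}. For general $W$ we determine the orbits, but we do not give a list of representatives in terms of roots.

The proof of Theorem \ref{thm-main} uses no normal forms in $W$. In rank $3$ we run a descent on Gram matrices, in the spirit of the work of Bowditch \cite{Bo} and Goldman \cite{Go} on Markoff triples. In higher rank we lift the factorizations of the Coxeter element to $G\backslash\Br_n$, treating their prefixes in order of increasing length. This step is suggested by Schofield's induction for exceptional modules (see \cite{Ri2}). It rests on the interplay between the absolute order and the Bruhat order, which was used in \cite{BDSW} and studied for finite groups by Biane and Josuat-Verg\`es \cite{BJ}. An essential input is the recent theorem of Wegener \cite{We} that a prefix of a Coxeter element is a Coxeter element of a reflection subgroup.

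\medskip

Section \ref{rigid} fixes the notation for curves and braids. Section \ref{canonical} collects results on prefixes and introduces their valleys. Section \ref{rank3} treats rank $3$. In Section \ref{reduction} we reduce the general case to rank $3$ and prove Theorems \ref{thm-in} and \ref{thm-main} and Corollary \ref{cor-dual}. Theorem \ref{thm-pq} is proved in Section \ref{family}. The last section proves two propositions stated in Section \ref{canonical}, one of which is Wegener's theorem.

\section{Rigid reflections}\label{rigid}

In this section we recall rigid reflections, using the disc model of \cite{FT,Ngu}. It is equivalent to the model of \cite{LL1,LY}, whose surface is a branched double cover. For standard facts on braids we refer to \cite{KT}.

\medskip

Let $D$ be a closed disc with $n$ punctures in a row and a base point on the boundary. Then $\pi_1(D)$ is free on the standard loops $f_1,\dots,f_n$.

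\begin{definition}
A \emph{curve} is an isotopy class of non-self-crossing paths from the base point to a puncture. For a curve $\eta$, let $f_\eta\in\pi_1(D)$ be the loop that follows $\eta$, encircles the puncture positively, and returns along $\eta$. Let $s(\eta)$ be the image of $f_\eta$ under $f_i\mapsto s_i$. The elements $s(\eta)$ are the \emph{rigid reflections} of $W$.
\end{definition}

The \emph{Hurwitz action} of $\Br_n$ on $n$-tuples of elements of any group is the right action
\[ (\dots,g_k,g_{k+1},\dots)\,\sigma_k=(\dots,g_{k+1},\,g_{k+1}^{-1}g_kg_{k+1},\dots). \]
Thus $\sigma_k$ moves an entry to the left unchanged, and $\sigma_k^{-1}$ moves an entry to the right unchanged. We identify $\Br_n$ with the mapping class group of $D$ so that $(\beta(f_1),\dots,\beta(f_n))=(f_1,\dots,f_n)\beta$. Its left action on curves is transitive, and the curve $\eta_1$ with loop $f_1$ has stabilizer $\langle\sigma_2,\dots,\sigma_{n-1}\rangle$. Writing $\bs=(s_1,\dots,s_n)$, we have
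\begin{equation}\label{eq-first}
s(\beta\eta_1)=\text{the first entry of }\bs\beta .
\end{equation}

For a tuple $\mathbf g$ and a set $K$ of indices, the \emph{subword} $g_K$ is the product of the $g_i$, $i\in K$, in increasing order. The \emph{$k$-th prefix} of $\mathbf g$ is $g_1\cdots g_k$. For a permutation $\tau$, the positive permutation braid $\beta_\tau$ is defined by $\beta_{\mathrm{id}}=1$ and $\beta_{\tau\circ(k,\,k+1)}=\beta_\tau\sigma_k$ whenever $\tau(k)<\tau(k+1)$.

\begin{lem}\label{lem-band}
\begin{enumerate}
\item Let $i<j$. If the entries of $(f_1,\dots,f_n)\kappa$ in positions $k,k+1$ are $f_i,f_j$, then $\kappa\sigma_k\kappa^{-1}=\sigma_{ij}$.
\item For $m\ge1$, the braid $\sigma_{ij}^m$ fixes $\mathbf g$ if and only if $g_ig_jg_i\cdots=g_jg_ig_j\cdots$, with $m$ factors on each side. In particular, $G$ fixes $\bs$.
\item The $k$-th prefix of $\mathbf g\beta_\tau$ is the subword $g_{\{\tau(1),\dots,\tau(k)\}}$.
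\end{enumerate}
\end{lem}

\begin{proof}
(1) The braid $\kappa\sigma_k\kappa^{-1}$ is the half twist in the disc bounded by the simple loop $f_if_j$. It is therefore independent of $\kappa$, and we may take $\kappa=\sigma_{j-1}\cdots\sigma_{i+1}$.

(2) By (1) this reduces to $n=2$, where it is a direct computation.

(3) If $i<j$ are not in $K$, then $g_{K\cup\{i\}}^{-1}g_{K\cup\{i,j\}}=g_K^{-1}g_{K\cup\{j\}}$. The claim follows by induction on the length of $\tau$.
\end{proof}

\section{Canonical factorizations and valleys}\label{canonical}

In this section we collect results on reflection subgroups and on the prefixes of the Coxeter element $c=s_1\cdots s_n$. Since the numbering of the $s_i$ is arbitrary, so is $c$.

\medskip

Let $\ell$ be the length function and $\le$ the Bruhat order of $W$. Let $V$ be the geometric representation, with simple roots $\alpha_i$ and invariant form $B(\alpha_i,\alpha_j)=-\cos(\pi/m_{ij})$. Write $\alpha_t$ for the positive root of a reflection $t$. We use the following results of Dyer \cite{Dy1,Dy2} on a subgroup $W'$ generated by reflections.

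\begin{itemize}
\item[(D1)] $W'$ is a Coxeter group on a canonical set $\chi(W')$ of reflections. A set of reflections generating $W'$ equals $\chi(W')$ if and only if $-2B(\alpha_t,\alpha_{t'})$ lies in
\[ \Theta=\{2\cos(\pi/m):m=2,3,\dots\}\cup[2,\infty) \]
for all its distinct members $t,t'$.
\item[(D2)] Each coset $uW'$ has a unique shortest element $v$, characterized by $va>v$ for all $a\in\chi(W')$. For $y\in W'$ and a reflection $t\in W'$, we have $vyt>vy$ if and only if $yt>y$ in $(W',\chi(W'))$. In particular, $y\mapsto vy$ preserves the Bruhat order.
\end{itemize}
Canonical generators and shortest coset elements are the same whether they are computed in $W$ or in an intermediate reflection subgroup.

Let $\rk w$ be the least number of reflections with product $w$, and let $X(w)$ be the set of tuples of $\rk w$ reflections with product $w$. These tuples are the \emph{factorizations} of $w$. We have $\rk c=n$, and $X(c)=\bs\Br_n$ by \cite[Theorem 1.4]{IS}; see also \cite{BDSW}. Write $u\preceq w$ if $u$ is a prefix of a factorization of $w$, and put $\NC=\{w:w\preceq c\}$. Hurwitz moves show that every subword of a factorization of $w$ is $\preceq w$.

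The next two propositions are proved in Section \ref{exceptional}.

\begin{prop}[Wegener \cite{We}]\label{prop-prefix}
Let $w\in\NC$. Then $X(w)$ is a single Hurwitz orbit, so that all factorizations of $w$ generate the same subgroup $W_w$. Moreover, $w$ has a factorization whose entries are the elements of $\chi(W_w)$.
\end{prop}

\begin{prop}\label{prop-values}
The numbers $|2B(\alpha_t,\alpha_{t'})|$, where $t,t'$ are distinct entries of a factorization of $c$, lie in $\Theta$. Only finitely many values occur below any given bound.
\end{prop}

A factorization with entries in $\chi(W_w)$ is called \emph{canonical}. It is a reduced word in $W_w$, so its subwords are the elements below $w$ in the Bruhat order of $W_w$. The subwords $c_J=s_J$ of $\bs$ are called \emph{standard}. We write $\supp(u)$ for the set of indices in a reduced word of $u$.

\begin{definition}
For $u\preceq w$ in $\NC$, the \emph{valley} $v(u,w)$ is the shortest element of the coset $uW_{u^{-1}w}$.
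\end{definition}

This coset contains $u$ and $w$, so $v(u,w)\le u$ and $v(u,w)\le w$ by (D2).

\begin{lem}\label{lem-valley}
Let $u\preceq w$ in $\NC$ and $v=v(u,w)$.
\begin{enumerate}
\item There are a canonical factorization $(a_1,\dots,a_k)$ of $u^{-1}w$ and an index $0\le j\le k$ such that $v=ua_1\cdots a_j$. In particular, $u\preceq v\preceq w$.
\item The element $v$ is a subword of a canonical factorization of $w$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $k=\rk(u^{-1}w)$. Take any canonical factorization $(a_1,\dots,a_k)$ of $u^{-1}w$. If $wa_i>w$ for all $i$, then $v=w$ and we are done.

Otherwise, let $a=a_i$ satisfy $w'=wa<w$. By the strong exchange property in $W_w$, the element $w'$ is obtained by deleting one letter from a canonical factorization of $w$. Hence $W_{w'}$ is a proper standard parabolic subgroup of $W_w$, and $a\notin W_{w'}$. Since
\[ u^{-1}w'=a_1\cdots a_{i-1}\,(aa_{i+1}a)\cdots(aa_ka), \]
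we have $u\preceq w'$ and $aa_la\in W_{w'}$ for $l>i$. If $a$ did not commute with such an $a_l$, then (D2) would give $a<aa_la$ in $W_w$, and hence $a\in W_{w'}$. So $a$ commutes with all later entries, and we may assume $i=k$.

Now $(a_1,\dots,a_{k-1})$ is a canonical factorization of $u^{-1}w'$. By induction, after reordering it, the element $v'=v(u,w')$ equals $ua_1\cdots a_j$ and is a subword of a canonical factorization of $w'$. We have $v'a_l>v'$ for $l<k$. Also $v'a>v'$, because $v'\in W_{w'}$ and $a\notin W_{w'}$. Thus $v=v'$ by (D2).
\end{proof}

\begin{cor}\label{cor-supp}
For $u\in\NC$ and $J=\supp(u)$, we have $v(u,c)=c_J$. In particular, $u\preceq c_J$ and $c_J\le u$.
\end{cor}

\begin{proof}
By Lemma \ref{lem-valley}, $v(u,c)=c_K$ for some $K$. From $c_K\le u$ we get $K\subset J$, and from $u\preceq c_K$ we get $J\subset K$.
\end{proof}

\begin{example}
In type $A_3$ with $m_{13}=2$, let $u=s_1s_2s_1$. Then $(s_1,s_3)$ is a canonical factorization of $u^{-1}c$, and $v(u,c)=us_1=s_1s_2$.
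\end{example}

\section{Coxeter groups of rank 3}\label{rank3}

In this section we prove Theorem \ref{thm-main} for $n=3$. For $n\le2$ it follows from Lemma \ref{lem-band} (2).

\medskip

Let $H\supset G$ be the stabilizer of $\bs$, and put
\begin{equation}\label{eq-delta}
\delta=\sigma_2\sigma_1=\sigma_1\sigma_{13}=\sigma_{13}\sigma_2 .
\end{equation}
Conjugation by $\delta$ permutes $\sigma_1,\sigma_2,\sigma_{13}$ cyclically, and $(t_1,t_2,t_3)\delta$ is the conjugate of $(t_3,t_1,t_2)$ by $t_3$. The element $\delta^3$ generates the center of $\Br_3$ and acts on $X(c)$ as conjugation by $c$. The assertion $H=G$ is therefore invariant under cyclic renumbering of the $s_i$, and there are three cases:
\[ \text{(a) all }m_{ij}\ge3;\qquad \text{(b) }m_{12}=2\text{ and }m_{13},m_{23}\ge3;\qquad\text{(c) }m_{13}=m_{23}=2. \]

In case (c), $s_3$ is not conjugate to $s_1$ or $s_2$, so a braid in $H$ returns the third strand to its place. Such a braid has the form $g\sigma_1^k$ with $g\in\langle\sigma_{13}^2,\sigma_2^2\rangle\subset G$, and $\sigma_1^k\in H$ implies $\sigma_1^k\in G$. Thus $H=G$. For the rest of the section we assume (a) or (b).

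\subsection{A height function}
Let $\Gamma$ be the connected graph with vertices $[\beta]=\beta\langle\delta\rangle$, $\beta\in\Br_3$, and with an edge between $[\beta]$ and $[\beta\sigma_1]$ for every $\beta$. It is the tree dual to the Farey tessellation. By \eqref{eq-delta}, the neighbors of $[\beta]$ are
\[ [\beta\sigma_1]=[\beta\sigma_2^{-1}],\qquad[\beta\sigma_2]=[\beta\sigma_{13}^{-1}],\qquad[\beta\sigma_{13}]=[\beta\sigma_1^{-1}]. \]
Hence any two neighbors of a vertex are $[\beta\sigma_1^{\pm1}]$ for a suitable representative $\beta$ of that vertex.

If $\bs\beta=(t_1,t_2,t_3)$, put
\[ \mu(\beta)=8B(\alpha_{t_1},\alpha_{t_2})B(\alpha_{t_1},\alpha_{t_3})B(\alpha_{t_2},\alpha_{t_3}),\qquad h([\beta])=\max(0,\mu(\beta)). \]
Changing the signs of the roots does not affect $\mu$. So the \emph{height} $h$ is well defined on $\Gamma$, it is invariant under left multiplication by $H$, and $h([1])=0$. The nonzero elements of $\Theta$ are at least $1$, so by Proposition \ref{prop-values} the height takes only finitely many values below any bound.

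Fix $\beta$ and write $\bs\beta\sigma_1^k=(r_k,r_{k+1},t)$ and $\mu_k=\mu(\beta\sigma_1^k)$. Choose roots $\gamma_k$ of $r_k$ such that
\begin{equation}\label{eq-gamma}
2B(\gamma_k,\gamma_{k+1})=x\ge0,\qquad\gamma_{k+1}=x\gamma_k-\gamma_{k-1}\qquad(k\in\mathbb Z).
\end{equation}
With $y_k=2B(\gamma_k,\alpha_t)$ we have $\mu_k=xy_ky_{k+1}$, and therefore
\begin{equation}\label{eq-mu}
\mu_0+\mu_1=x^2y_1^2,\qquad \mu_{-1}-2\mu_0+\mu_1=x\bigl(x(y_0^2+y_1^2)-4y_0y_1\bigr).
\end{equation}

Let $Z$ be the component of $[1]$ in the subgraph on the vertices of height $0$.

\begin{lem}\label{lem-Z}
\begin{enumerate}
\item We have $Z=\{[1]\}$ in case {\rm(a)}, and $Z=\{[\sigma_1^k]:k\in\mathbb Z\}$ in case {\rm(b)}.
\item If $[\beta]\in GZ$ and $\sigma_1^m$ fixes $\bs\beta$, then $\beta\sigma_1^m\beta^{-1}\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $[\beta]$ and $[\beta\sigma_1]=[\beta\sigma_2^{-1}]$ both have height $0$, then $x=0$ or $y_1=0$ by \eqref{eq-mu}. By cyclic symmetry, every neighbor of height $0$ of such a vertex $[\beta]$ is of the form $[\beta\sigma_{ij}^{\pm1}]$, where the entries $i$ and $j$ of $\bs\beta$ commute. This gives (1).

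(2) Write $\beta=g\sigma_1^k\delta^l$ with $g\in G$, where $k=0$ in case (a) and $k\in\{0,1\}$ in case (b). Since $\sigma_1\sigma_{13}\sigma_1^{-1}=\sigma_2$ and $\sigma_1\sigma_2\sigma_1^{-1}=\sigma_1^2\sigma_{13}\sigma_1^{-2}$, the braid $\beta\sigma_1\beta^{-1}$ is conjugate under $G$ to some $\sigma_{ij}$. Then $\sigma_{ij}^m\in H$, and so $\sigma_{ij}^m\in G$ by Lemma \ref{lem-band} (2).
\end{proof}

\begin{lem}\label{lem-peak}
Every vertex of height $0$ lies in $GZ$.
\end{lem}

\begin{proof}
Take a path from $[1]$ to a vertex $o$ of height $0$. We use induction first on the maximal height $M$ along the path, and then on the number of times $M$ is attained. If $M=0$, then $o\in Z$. So assume that $M>0$ and that the path does not backtrack.

Write the first vertex of height $M$ as $[\beta]$, with predecessor $[\beta\sigma_1^{-\epsilon}]$ and successor $[\beta\sigma_1^{\epsilon}]$, where $\epsilon=\pm1$. Then $\mu_{-\epsilon}<\mu_0=M$ and $\mu_\epsilon\le M$. The second formula in \eqref{eq-mu} forces $0<x<2$. Hence $x=2\cos(\pi/m)$ with $m\ge3$ by Proposition \ref{prop-values}, and $\sigma_1^m$ fixes $\bs\beta$.

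The recursion \eqref{eq-gamma} gives $y_{k+m}=-y_k$ and $\mu_k=A+A'\cos(2\pi k/m+\psi)$ for constants $A,A',\psi$. It follows that $\mu_{-\epsilon k}<M$ for $1\le k\le m-2$. Since the $y_k$ change sign, we also have $\mu_{-\epsilon k}\le0$ for some $k$ with $1\le k\le m-1$. For this $k$, the vertex $[\beta\sigma_1^{-\epsilon k}]$ has height $0$ and is joined to $[1]$ by a path of height less than $M$. By induction it lies in $GZ$, and Lemma \ref{lem-Z} (2) gives $g=\beta\sigma_1^{-\epsilon m}\beta^{-1}\in G$.

Now follow the given path up to $[\beta\sigma_1^{-\epsilon}]$, continue through the vertices $[\beta\sigma_1^{-\epsilon k}]$ to $[\beta\sigma_1^{-\epsilon(m-1)}]=g[\beta\sigma_1^\epsilon]$, and then follow the $g$-translate of the rest of the given path. The new path ends at $go$, has height at most $M$, and attains $M$ fewer times. By induction $go\in GZ$.
\end{proof}

\subsection{The stabilizer}
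We use the homomorphism $\Br_3\to\mathrm{SL}_2(\mathbb Z)$ given by
\begin{equation}\label{eq-sl2}
\sigma_1\mapsto\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad\sigma_2\mapsto\begin{pmatrix}1&-1\\0&1\end{pmatrix}.
\end{equation}
The preimage of $\{\pm1\}$ is $\langle\delta^3\rangle$. Recall also that an infinite irreducible Coxeter group has trivial center, and that its Coxeter elements have infinite order \cite{Ho}.

\begin{prop}\label{prop-rank3}
Theorem \ref{thm-main} holds for $n=3$.
\end{prop}

\begin{proof}
If $\beta\in H$, then $[\beta]$ has height $0$. By Lemma \ref{lem-peak} we may assume $[\beta]\in Z$.

In case (a), $\beta=\delta^l$. Then $\delta^{3l}\in H$, so $c^l$ is central in $W$, and $l=0$.

In case (b), $\beta=\sigma_1^k\delta^l$. The first two entries of $\bs\beta=\bs$ commute, so $l=3j$ for some integer $j$. Then $c^j$ commutes with $s_3$. Since $s_3cs_3=c^{-1}$, we get $c^{2j}=e$. If $j=0$, then $k$ is even and $\beta\in G$. This settles the case of infinite $W$.

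If $W$ is finite, then $\{q,r\}=\{m_{23},m_{13}\}$ is $\{3,3\}$, $\{3,4\}$ or $\{3,5\}$, and $c$ has order $4$, $6$ or $10$. To reduce to $j=0$, it suffices to show that $G$ contains $\delta^6\sigma_1^{-1}$, $\delta^9$ or $\delta^{15}$, respectively. With $q=m_{23}$ and $r=m_{13}$, consider
\[ \omega=\sigma_2^q\sigma_1^2\sigma_{13}^r=\sigma_2^q\sigma_1\sigma_2^r\sigma_1\in G . \]
Its matrix has trace $(q-2)(r-2)-2$. For $\{3,4\}$ the trace is $0$, so $\omega^2$ is central, and comparing exponent sums gives $\omega^2=\delta^9$. For $\{3,5\}$ the trace is $1$, and likewise $\omega^3=\delta^{15}$. For $\{3,3\}$, the matrix of $\sigma_2^3\sigma_1$ has trace $-1$, so $(\sigma_2^3\sigma_1)^3=\delta^6$. Hence $\delta^6\sigma_1^{-1}=\omega\sigma_2^3\in G$.
\end{proof}

\section{Reduction to rank 3}\label{reduction}

In this section we prove Theorem \ref{thm-main} by induction on the rank. Until Section \ref{sub-main}, we assume that $n\ge4$ and that the theorem holds for all Coxeter groups of smaller rank.

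\medskip

Consider the $\Br_n$-equivariant surjection
\[ \pr:G\backslash\Br_n\longrightarrow X(c),\qquad G\beta\mapsto\bs\beta . \]
We will construct an equivariant section of it. Let $\NC^\circ=\NC\setminus\{e,c\}$. For $w\in\NC^\circ$ with $\rk w=k$, let $X_w=X(w)\times X(w^{-1}c)$ be the set of factorizations of $c$ with prefix $w$. Put
\[ P_k'=\langle\sigma_1,\dots,\sigma_{k-1}\rangle,\qquad P_k''=\langle\sigma_{k+1},\dots,\sigma_{n-1}\rangle,\qquad P_k=P_k'\times P_k''. \]
By Proposition \ref{prop-prefix}, $X_w$ is a single $P_k$-orbit. Similarly, if $u$ and $w$ are comparable under $\preceq$, then $X_u\cap X_w$ is a single orbit of the group generated by the $\sigma_i$ with $i\ne\rk u,\rk w$. If they are not comparable, the intersection is empty.

\begin{definition}
A \emph{lifting} over $E\subset\NC^\circ$ is a map $\phi:\bigcup_{u\in E}X_u\to G\backslash\Br_n$ such that $\pr\circ\phi=\mathrm{id}$ and $\phi$ is $P_{\rk u}$-equivariant on $X_u$ for every $u\in E$.
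\end{definition}

\begin{lem}\label{lem-orbit}
Let $Y$ be a $P_k$-orbit with $\pr(Y)=X_w$.
\begin{enumerate}
\item If $\pr$ is injective on one $P_k'$-orbit in $Y$, then it is injective on all of them. The same holds for $P_k''$. If it is injective on both kinds of orbits, then $\pr:Y\to X_w$ is bijective.
\item Let $y\in Y$ and $\pr(y)=\bt$, and suppose that $(t_1,\dots,t_k)$ is canonical. If $\sigma_{il}^m$ fixes $y$ whenever $i<l\le k$ and $t_it_l$ has finite order $m$, then $\pr$ is injective on $yP_k'$. The analogous statement holds for $(t_{k+1},\dots,t_n)$ and $P_k''$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each of the commuting groups $P'_k$, $P''_k$ permutes the orbits of the other transitively. If $\beta'\in P_k'$ and $\beta''\in P_k''$ are such that $\beta'\beta''$ fixes $\pr(y)$, then each of them fixes $\pr(y)$, and hence $y$.

(2) By Theorem \ref{thm-main} for $W_w$, these braids generate the stabilizer of $\bt$ in $P_k'$. For $P''_k$, use $W_{w^{-1}c}$.
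\end{proof}

\subsection{Standard elements}

\begin{lem}\label{lem-base}
There is a lifting over the set of standard elements of $\NC^\circ$.
\end{lem}

\begin{proof}
Put $y_\tau=G\beta_\tau$. Let $J\subset\{1,\dots,n\}$ have $k$ elements, $0<k<n$. The points $y_\tau$ with $\tau(\{1,\dots,k\})=J$ lie in one $P_k$-orbit $Y_J$, and $\pr(Y_J)=X_{c_J}$ by Lemma \ref{lem-band} (3). It suffices to prove that $\pr$ is injective on each $Y_J$. Indeed, for $J\subset K$ the resulting inverse maps agree at some $\bs\beta_\tau$, and hence on all of $X_{c_J}\cap X_{c_K}$.

First take $\tau$ increasing on $\{1,\dots,k\}$. Then the first $k$ entries of $\bs\beta_\tau$ are $s_{\tau(1)},\dots,s_{\tau(k)}$, and $\beta_\tau\sigma_{il}\beta_\tau^{-1}=\sigma_{\tau(i)\tau(l)}$ for $i<l\le k$ by Lemma \ref{lem-band} (1). By Lemma \ref{lem-orbit} and the definition of $G$, we conclude:
\begin{equation}\label{eq-inj}
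\text{$\pr$ is injective on $y_\tau P_k'$ for every permutation $\tau$ and every $k<n$.}
\end{equation}

Since $P_k''\subset P_1''$, it remains to show that $\pr$ is injective on $y_\tau P_1''$. We may take $\tau$ increasing on $\{2,\dots,n\}$. With $j=\tau(1)$, we have
\[ \bs\beta_\tau=(s_j,\ s_js_1s_j,\dots,s_js_{j-1}s_j,\ s_{j+1},\dots,s_n). \]
The positive roots of the last $n-1$ entries have pairwise nonpositive products. By Proposition \ref{prop-values} and (D1), these entries form a canonical factorization. For $2\le i<l$, write $\sigma_{il}=\kappa\sigma_2\kappa^{-1}$, where $\kappa$ moves the entries $i,l$ leftwards, unchanged, to positions $2,3$. Then $y_\tau\kappa=y_{\tau'}$ for some $\tau'$. If $\sigma_{il}^m$ fixes $\pr(y_\tau)$, then $\sigma_2^m$ fixes $\pr(y_{\tau'})$, and so it fixes $y_{\tau'}$ by \eqref{eq-inj} with $k=3$. Thus $\sigma_{il}^m$ fixes $y_\tau$, and Lemma \ref{lem-orbit} (2) applies.
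\end{proof}

\subsection{The remaining elements}

\begin{lem}\label{lem-step}
Let $w\in\NC^\circ$ be non-standard. Suppose that $E\subset\NC^\circ\setminus\{w\}$ consists of all elements of $\NC^\circ$ that are standard or shorter than $w$, together with some elements of length $\ell(w)$. Then every lifting $\phi$ over $E$ extends to $E\cup\{w\}$.
\end{lem}

\begin{proof}
Let $k=\rk w$, and let $L$ be the set of elements of $E$ comparable with $w$ under $\preceq$. Everything Bruhat-below a standard element is standard. Hence
\begin{equation}\label{eq-notabove}
\text{no element $u\in E$ satisfies $w\le u$.}
\end{equation}
In particular, for $u\in L$ the valley of $u$ and $w$ is different from $w$. It is then shorter than $w$ and lies in $L$.

For each $u\in L$, the set $\phi(X_u\cap X_w)$ lies in a single $P_k$-orbit, and comparable elements of $L$ give the same orbit. We will show that $L$ is nonempty and connected under comparability, so that all its elements give one orbit $Y$. We will also show that $\pr$ is injective on $Y$. Then $(\pr|_Y)^{-1}$ is the required extension to $X_w$.

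Call a move $\bt\mapsto\bt\sigma_i^{\pm1}$ \emph{admissible} if $\bt$ has a prefix in $E$ of rank different from $i$. The map $\phi$ commutes with admissible moves. So if a braid is represented by a closed sequence of admissible moves starting at $\bt$, it fixes $\phi(\bt)$.

By Lemma \ref{lem-valley} and Corollary \ref{cor-supp}, there is a canonical factorization $(a_1,\dots,a_{n-k})$ of $w^{-1}c$ such that
\[ v(w,c)=c_J=wa_1\cdots a_j,\qquad J=\supp(w). \]
Here $j\ge1$, since $w$ is not standard. By (D2), a proper subword of $a_j\cdots a_1$, multiplied on the left by $c_J$, is shorter than $w=c_Ja_j\cdots a_1$. We distinguish four cases.

\smallskip
\emph{Case 1}: $2\le k\le n-2$. The set $L$ contains an element $u\prec w$, namely any member of $\chi(W_w)$, and the element $u'=wa_1\succ w$. Every element below $w$ is comparable with every element above $w$, so $L$ is connected. The map $\phi$ is $P_k''$-equivariant on $X_u\cap X_w$ and $P_k'$-equivariant on $X_{u'}\cap X_w$. Hence $\pr$ is injective on $Y$ by Lemma \ref{lem-orbit} (1).

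\smallskip
\emph{Case 2}: $k=n-1$. Let $(b_1,\dots,b_k)$ be a canonical factorization of $w$. The proper nonempty subwords $b_K$ lie in $L$, and they form a connected set because $k\ge3$. Each $u\in L$ satisfies $u\preceq v(u,w)$, and $v(u,w)$ is one of these subwords by Lemma \ref{lem-valley} (2). So $L$ is connected.

The group $P_k''$ is trivial. Let $\bt=(b_1,\dots,b_k,w^{-1}c)$. For $i<l\le k$, write $\sigma_{il}=\kappa\sigma_1\kappa^{-1}$, where $\kappa$ moves $b_i,b_l$ unchanged to the front. By Lemma \ref{lem-band} (3), the first $k-1\ge2$ prefixes of each intermediate tuple lie in $E$, so the moves of $\kappa$ are admissible. The subsequent moves $\sigma_1$ preserve the prefix $b_ib_l\in E$. Hence $\sigma_{il}^m$ fixes $\phi(\bt)$ whenever it fixes $\bt$, and Lemma \ref{lem-orbit} applies.

\smallskip
In the remaining cases $k=1$, and $P_1'$ is trivial. Let $\bt=(w,a_1,\dots,a_{n-1})$. For $i<l$, let $\theta=\sigma_{i+1,l+1}$ be the band generator belonging to $a_i,a_l$. Besides connectedness, we must check that the powers of $\theta$ are represented by admissible moves starting at $\bt$.

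\smallskip
\emph{Case 3}: $k=1$ and $j=n-1$, so that $c_J=c$. For proper nonempty $K\subset\{1,\dots,n-1\}$, the elements $u_K=ca_K^{-1}$ are shorter than $w$ and lie in $L$. They form a connected set because $n-1\ge3$. Let $u\in L$ and $z=u^{-1}c\ne e$. Corollary \ref{cor-supp}, applied in $W_{w^{-1}c}$, gives a nonempty $K$ with $z\preceq a_K$ and $a_K\le z$ in that group. Then $ca_K^{-1}\preceq u$, and $ca_K^{-1}\le u$ by (D2). By \eqref{eq-notabove}, $K$ is proper. So $L$ is connected.

Write $\theta=\kappa\sigma_{n-1}\kappa^{-1}$, where $\kappa$ moves $a_i,a_l$ unchanged to the last two positions. In each intermediate tuple, the products of final segments are subwords $a_K$. So the prefixes of ranks $2,\dots,n-1$ are among the $u_K$, and the moves of $\kappa$ are admissible. The subsequent moves $\sigma_{n-1}$ preserve the prefix $u_{\{i,l\}}\in E$.

\smallskip
\emph{Case 4}: $k=1$ and $j<n-1$, so that $c_J\in L$. Let $u\in L$ and $v=v(w,u)$. Then $v\in L$ and $v\preceq u$. As $v\le w$, we have $\supp(v)\subset J$, and so $v\preceq c_J$ by Corollary \ref{cor-supp}. Hence $L$ is connected.

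If $l\le j$ or $j<i$, then $\theta\in P_{j+1}$, and this group preserves the prefix $c_J$. Suppose $i\le j<l$. Write $\theta=\kappa\sigma_{j+1}\kappa^{-1}$, where $\kappa\in P_{j+1}$ moves $a_i,a_l$ unchanged to positions $j+1,j+2$. The moves of $\kappa$ are admissible, and the subsequent moves $\sigma_{j+1}$ preserve the prefixes $c_Ja_i$ and $c_Ja_l$. If $j\ge2$, then $c_Ja_i$ has rank $j$ and is shorter than $w$, so it lies in $E$. If $j=1$, then $c_Ja_l\le c_Ja_2\cdots a_{n-1}=c$ by (D2). Thus $c_Ja_l$ is standard of rank $3<n$, and it lies in $E$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}\label{sub-main}
\begin{proof}
By Section \ref{rank3} and induction, we may make the assumptions of this section. Start with the lifting of Lemma \ref{lem-base}. Enumerate the non-standard elements of $\NC^\circ$ in order of weakly increasing length; there are finitely many of each length. Adding them one at a time by Lemma \ref{lem-step}, we obtain a lifting $\phi$ over $\NC^\circ$. Every move is now admissible, so $\phi$ is a $\Br_n$-equivariant section of $\pr$. Since $\Br_n$ acts transitively on $G\backslash\Br_n$, the section is surjective. Hence $\pr$ is injective.
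\end{proof}

\subsection{Proof of Theorem \ref{thm-in}}
\begin{proof}
By \eqref{eq-first} and Lemma \ref{lem-band} (2), the function $s$ is constant on $G$-orbits, and it is onto by definition. Suppose $s(\beta\eta_1)=s(\beta'\eta_1)$. Then $\bs\beta$ and $\bs\beta'$ have the same first entry. By Proposition \ref{prop-prefix}, $\bs\beta\kappa=\bs\beta'$ for some $\kappa\in\langle\sigma_2,\dots,\sigma_{n-1}\rangle$. Theorem \ref{thm-main} gives $g=\beta'\kappa^{-1}\beta^{-1}\in G$, and $g\beta\eta_1=\beta'\eta_1$.
\end{proof}

\subsection{Proof of Corollary \ref{cor-dual}}
The Artin group $A$ has generators $x_1,\dots,x_n$ and relations $x_ix_jx_i\cdots=x_jx_ix_j\cdots$, with $m_{ij}<\infty$ factors on each side. The dual Artin group $A^\vee$ has a generator $[t]$ for each reflection $t\preceq c$, that is, for each rigid reflection. Its relations are $[t][t']=[t'][t'tt']$, where $t,t'$ are consecutive entries of a factorization of $c$; see \cite[Section 2]{OB} for equivalent definitions.

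\begin{proof}
The relations of $A^\vee$ imply that $([s_1],\dots,[s_n])\beta=([t_1],\dots,[t_n])$ whenever $\bs\beta=\bt$. Hence the $[s_i]$ generate $A^\vee$, and they satisfy the relations of $A$ by Lemma \ref{lem-band} (2). So $x_i\mapsto[s_i]$ defines a surjection $A\to A^\vee$, which is the canonical map.

Conversely, send $[s(\eta)]$ to the image of $f_\eta$ under $f_i\mapsto x_i$. Since $G$ fixes $(x_1,\dots,x_n)$, this is well defined by Theorem \ref{thm-in}. It takes the entries of $\bs\beta$ to those of $(x_1,\dots,x_n)\beta$, so it respects the relations of $A^\vee$. We obtain a left inverse of the canonical map, which is therefore an isomorphism.
\end{proof}

\section{A family of rank 3 Coxeter groups}\label{family}

In this section we prove Theorem \ref{thm-pq}. Let $W=W(p,q)$, so that $G=\langle g_1,g_2\rangle$ with $g_1=\sigma_1^p$ and $g_2=\sigma_2^q$.

\medskip

Triangulate $\mathbb R^2$ by the horizontal, antidiagonal and vertical lines through the lattice points, labeled $1$, $2$ and $3$, respectively. For coprime $a,b>0$, the element $s([a,b])$ is the product of the $s_i$ along the labels crossed by the open segment from $(0,0)$ to $(a,b)$; see \cite{LY}. We also put $s([1,0])=s_1$ and $s([0,1])=s_3$.

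Let $\mathcal P$ be the preimage of the set of primitive vectors in the universal cover of $\mathbb R^2\setminus\{0\}$. We identify the closed first quadrant with one of its lifts. Lift the matrices \eqref{eq-sl2} so that $\sigma_1$ fixes $[0,1]$ and $\sigma_2$ fixes $[1,0]$. This identifies $\Br_3$ with the preimage of $\mathrm{SL}_2(\mathbb Z)$ in the universal cover of $\mathrm{SL}_2(\mathbb R)$, and $\zeta=\delta^3$ becomes the rotation by $\pi$. The action on $\mathcal P$ is transitive, and $[1,0]$ has stabilizer $\langle\sigma_2\rangle$. So $\beta[1,0]\mapsto\beta\eta_1$ identifies $\mathcal P$ with the set of curves.

\begin{lem}\label{lem-segment}
The curve corresponding to a primitive vector $[a,b]$ in the first quadrant gives the reflection $s([a,b])$.
\end{lem}

\begin{proof}
Let $r(u)$ be the reflection of the curve $u\in\mathcal P$. Since $[1,1]=\sigma_1[1,0]$ and $[0,1]=\delta[1,0]$, formula \eqref{eq-first} shows that $\bs\beta=(r(\beta[1,0]),r(\beta[1,1]),r(\beta[0,1]))$. Thus $r$ and $s$ agree on $[1,0]$ and $[0,1]$, and
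\[ r(u+v)=r(u)\,s_1s_2s_3\,r(v) \]
for $u,v$ in the first quadrant with $\det(u,v)=1$. The function $s$ satisfies the same recursion. Indeed, the segment to $u+v$ can be deformed, without crossing a lattice point, into a path that follows $u$, passes the point $u$ on the left across edges $1,2,3$, and then follows $v$. If $u=[1,0]$ or $v=[0,1]$, the first or last of these crossings is absent, in agreement with our convention. Every coprime pair $a,b>0$ is such a sum $u+v$, and the lemma follows by induction.
\end{proof}

The simple reflections of $\mathcal H(p,q)$ are $\rho_1[a,b]=[qb-a,b]$ and $\rho_2[a,b]=[a,pa-b]$. The real roots are the images of $[1,0]$ and $[0,1]$ under $\langle\rho_1,\rho_2\rangle$. The positive imaginary roots are the images of the positive integer vectors with $2/p\le a/b\le q/2$ \cite[Theorem 5.4]{Kac}. Let $\mathcal I\subset\mathcal P$ be the set of reduced positive imaginary roots.

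\begin{proof}[Proof of Theorem \ref{thm-pq}]
By Theorem \ref{thm-in} and Lemma \ref{lem-segment}, we must show that each $G$-orbit in $\mathcal P$ contains exactly one reduced positive root.

We first work on the projective line with coordinate $a/b$. Let $\rho_0[a,b]=[-a,b]$. The involutions $\rho_0,\rho_1,\rho_2$ exchange the disjoint open intervals $(-\infty,0)$, $(q/2,\infty)$, $(0,2/p)$, respectively, with the interiors of their complements. Let $F=\{0,\infty\}\cup[2/p,q/2]$. By ping-pong, the $\rho_i$ generate a free product $R$ of three groups of order $2$, and an element of $R$ taking a point of $F$ into $F$ is a product of generators fixing that point. Every rational point can be moved into $F$: if $a,b>0$ and $a/b\notin F$, then $\rho_1$ or $\rho_2$ decreases $|a|+|b|$.

Projectively, $g_1=\rho_2\rho_0$ and $g_2=\rho_0\rho_1$. So $G$ maps isomorphically onto the even subgroup of $R$. Consequently, every rational point is $G$-equivalent to $\infty$, to $0$, or to the image of an element of $\mathcal I$, and these three possibilities exclude each other. The stabilizers of $\infty$ and $0$ are $\langle g_2\rangle$ and $\langle g_1\rangle$. An element of $G$ relating the images of two elements of $\mathcal I$ is a power of $g_1g_2$.

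The lifts to $\mathcal P$ of a rational point form a free $\langle\zeta\rangle$-orbit. Let $C$ be the lift of $\rho_2\rho_1$ that preserves $\mathcal I$. The matrix of $g_1g_2$ is $-\rho_2\rho_1$, and $g_1g_2[1,0]=[1,p]$ lies between $\mathcal I$ and $\zeta\mathcal I$. Hence $g_1g_2=\zeta C$, which maps $\zeta^k\mathcal I$ onto $\zeta^{k+1}\mathcal I$. It follows that each $G$-orbit contains exactly one element of
\[ \mathcal I\ \cup\ \{\zeta^k[1,0]:k\in\mathbb Z\}\ \cup\ \{\zeta^k[0,1]:k\in\mathbb Z\}. \]
Finally, the reduced positive real roots are
\[ C^{-k}[1,0],\qquad\zeta C^k[1,0],\qquad C^k[0,1],\qquad\zeta^{-1}C^{-k}[0,1]\qquad(k\ge1). \]
Since $\zeta C\in G$, they are $G$-equivalent to $\zeta^k[1,0]$, $\zeta^{1-k}[1,0]$, $\zeta^{-k}[0,1]$ and $\zeta^{k-1}[0,1]$, respectively. Each of the remaining orbits thus occurs exactly once.
\end{proof}

\begin{example}
Let $(p,q)=(2,3)$. The vector $[4,1]$ is not a root, and $g_2$ takes it to the imaginary root $[1,1]$. Accordingly, $s([4,1])=(s_2s_3)^3s_2=s_2=s([1,1])$.
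\end{example}

\section{Exceptional sequences for $W$}\label{exceptional}

In this section we prove Propositions \ref{prop-prefix} and \ref{prop-values}. The first is the main theorem of \cite{We}, and we use the same unfolding as that paper. We include a proof, adapting the descent of Crawley-Boevey \cite{CB}, because it also yields the second.

\subsection{Representations of quivers}
Consider finite-dimensional complex representations of an acyclic quiver. A module is \emph{exceptional} if it is indecomposable without self-extensions. A sequence of such modules is exceptional if $\Hom$ and $\Ext^1$ vanish from each term to every earlier term. It is \emph{complete} if its length is the number of vertices. Let $(\,,\,)$ be the symmetrization of the Euler form $\dim\Hom-\dim\Ext^1$. We use the following facts.

\begin{itemize}
\item[(Q1)] A consecutive pair $(E,F)$ in an exceptional sequence can be replaced by a pair $(F,E')$ with $\underline\dim E'=\pm(\underline\dim E-(E,F)\underline\dim F)$, and symmetrically by a pair $(F',E)$ \cite{CB}.
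\item[(Q2)] If $E,F$ are indecomposable and $\Ext^1(F,E)=0$, then a nonzero map $E\to F$ is injective or surjective \cite[Lemma 4.1]{HR}.
\item[(Q3)] A module without self-extensions is determined by its dimension vector, since its orbit is open and dense.
\item[(Q4)] If there are no nonzero maps between distinct ones among the first $r$ terms of a complete exceptional sequence, then these terms are the simple objects of the perpendicular category of the remaining terms \cite{CB,Ri1}.
\end{itemize}
An injection $E\to F$ induces surjections $\Ext^1(F,Y)\to\Ext^1(E,Y)$, and a surjection $E\to F$ induces surjections $\Ext^1(Y,E)\to\Ext^1(Y,F)$. So by (Q2), if $E$ precedes $F$ in an exceptional sequence, then $\Hom(E,F)$ and $\Ext^1(E,F)$ are not both nonzero. In particular, both vanish if $(E,F)=0$.

\subsection{Blocks}
Let $\Lambda=\prod_m\{1,\dots,m-1\}$, where $m$ runs over the finite values among the $m_{ij}$, $i<j$. Let $M_m$ be the $\Lambda\times\Lambda$ matrix acting as the adjacency matrix of a path on the factor $m$ and as the identity on the other factors. Let $M_\infty$ be twice the identity. The positive vector $d$ with $d_\lambda=\prod_m\sin(\lambda_m\pi/m)$ satisfies $M_{m_{ij}}d=-2B(\alpha_i,\alpha_j)d$.

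Let $Q$ be the quiver with vertices $(i,\lambda)$, $1\le i\le n$, $\lambda\in\Lambda$, and with $M_{m_{ij}}(\lambda,\nu)$ arrows from $(i,\lambda)$ to $(j,\nu)$ for $i<j$. Define linear maps $\varpi:\mathbb R^{Q_0}\to V$ and $\iota:V\to\mathbb R^{Q_0}$ by $\varpi(e_{i,\lambda})=d_\lambda\alpha_i$ and $\iota(\alpha_i)=\sum_\lambda d_\lambda e_{i,\lambda}$. Then
\begin{equation}\label{eq-adj}
(\iota(v),y)=2B(v,\varpi(y)).
\end{equation}

\begin{definition}
A \emph{block} over a reflection $t$ is a family $(E_\lambda)_{\lambda\in\Lambda}$ of exceptional modules, with no $\Hom$ or $\Ext^1$ between distinct members, such that
\[ \varpi(\underline\dim E_\lambda)=d_\lambda\alpha_t\qquad\text{and}\qquad\sum_\lambda d_\lambda\,\underline\dim E_\lambda=\iota(\alpha_t). \]
A \emph{block sequence} over $\bt\in X(c)$ consists of blocks $(E_{i,\lambda})_\lambda$ over the $t_i$ whose concatenation is an exceptional sequence.
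\end{definition}

For a block sequence and $i<j$, let $N^{ij}$ be the integer matrix with entries $(E_{i,\lambda},E_{j,\nu})$, and let $b_{ij}=2B(\alpha_{t_i},\alpha_{t_j})$. By \eqref{eq-adj},
\begin{equation}\label{eq-eigen}
N^{ij}d=(N^{ij})^{\mathsf T}d=b_{ij}d .
\end{equation}

\begin{lem}\label{lem-block}
\begin{enumerate}
\item There is a block sequence over every $\bt\in X(c)$.
\item Two blocks over the same reflection consist of the same modules.
\item In a block sequence, let $i<j$. There is a nonzero map from a member of block $i$ to a member of block $j$ if and only if $b_{ij}>0$. In that case, either $b_{il}\ge0$ for all $i<l<j$, or $b_{lj}\ge0$ for all $i<l<j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The simple modules form a block sequence over $\bs$. Since $X(c)=\bs\Br_n$, it suffices to lift the moves $\sigma_i^{\pm1}$. Use (Q1) to move every member of block $i$ across block $i+1$. The new dimension vectors are
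\[ \pm\Bigl(\underline\dim E_{i,\lambda}-\sum_\nu N^{i,i+1}_{\lambda\nu}\,\underline\dim E_{i+1,\nu}\Bigr). \]
By \eqref{eq-eigen}, their images under $\varpi$ are $\pm d_\lambda\,t_{i+1}(\alpha_{t_i})$. So the sign is that of the root $t_{i+1}(\alpha_{t_i})$ for every $\lambda$, and both conditions on dimension vectors follow from \eqref{eq-eigen}. The new vectors arise from the old ones by an isometry, up to sign, so they are pairwise orthogonal. Hence we get a block over $t_{i+1}t_it_{i+1}$. The move $\sigma_i^{-1}$ is symmetric.

(2) For two such blocks, the rational linear system $\sum k_\lambda\underline\dim E_\lambda=\sum k'_\lambda\underline\dim E'_\lambda$ has a positive real solution, and hence a positive integer solution. Then $\bigoplus E_\lambda^{k_\lambda}\cong\bigoplus (E'_\lambda)^{k'_\lambda}$ by (Q3), and the Krull--Schmidt theorem applies.

(3) If $b_{ij}>0$, then $N^{ij}$ has a positive entry, which gives a nonzero map. Conversely, take a nonzero map $E_{i,\lambda}\to E_{j,\nu}$. If it is injective, then $\Ext^1(E_{i,\lambda},Y)=0$ for all $Y$ in the blocks $l\le j$. So row $\lambda$ of $N^{il}$ is nonnegative for $i<l\le j$, and it is nonzero for $l=j$. By \eqref{eq-eigen}, $b_{il}\ge0$ and $b_{ij}>0$. If the map is surjective, the same argument with columns gives $b_{lj}\ge0$ and $b_{ij}>0$.
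\end{proof}

\subsection{Proofs of the propositions}

\begin{proof}[Proof of Proposition \ref{prop-values}]
We may assume that $t,t'$ are consecutive entries. We claim that a power of the Hurwitz move takes $(t,t')$ to a pair whose positive roots have nonpositive product. Choose roots $\gamma_k$ as in \eqref{eq-gamma}. If $x<2$, they form an orbit of a nontrivial rotation of a Euclidean plane, so they do not all have the same sign. If $x\ge2$, they represent all reflections of $\langle t,t'\rangle$ and have pairwise positive products, so by (D1) they again do not all have the same sign. Thus some $\gamma_k,\gamma_{k+1}$ have opposite signs, which proves the claim.

These moves do not change $|B(\alpha_t,\alpha_{t'})|$, so we may assume that the number in question is $-b_{ij}\ge0$. By Lemma \ref{lem-block} (3), $-N^{ij}$ is a nonnegative integer matrix, and by \eqref{eq-eigen} its operator norm is $-b_{ij}$. The norm of an integer matrix lies in $\Theta$, by Kronecker's theorem \cite[Theorem 1.1.1]{GHJ}. Only finitely many integer $\Lambda\times\Lambda$ matrices have norm below a given bound.
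\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-prefix}]
In a given Hurwitz orbit in $X(w)$, choose $(t_1,\dots,t_k)$ with $\sum\ell(t_i)$ minimal, and extend it to a factorization of $c$. Suppose that $b_{ij}>0$ for some $i<j\le k$, and take $j-i$ minimal. By Lemma \ref{lem-block} (3), one of $t_i,t_j$ commutes with all entries between them. So we may assume $j=i+1$. By the previous proof and (D1), Hurwitz moves replace $t_i,t_{i+1}$ by the canonical generators of $\langle t_i,t_{i+1}\rangle$. By (D2), these are both shorter than any other reflection of that group, which contradicts minimality. Hence $b_{ij}\le0$ for all $i<j\le k$. By Proposition \ref{prop-values} and (D1), the $t_i$ are the canonical generators of the group they generate.

Take two such tuples from two Hurwitz orbits, extend both by the same factorization of $w^{-1}c$, and choose block sequences over the results. By Lemma \ref{lem-block} (2), the last $n-k$ blocks consist of the same modules. By Lemma \ref{lem-block} (3) and (Q4), so do the first $k$ blocks taken together. Applying $\varpi$, we see that the two tuples have the same entries. They are then two reduced words without repeated letters for the same element of a Coxeter group. Such words differ by commutations, which are Hurwitz moves.
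\end{proof}

\end{document}
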